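# Exact critical behaviour of a lattice polymer model at its integrable point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vertex-interacting self-avoiding walk at the collapse point of Blöte and Nienhuis, where simulations have suggested behaviour like that of the $\theta$-point. We prove that the critical weight of walks crossing a strip of width $L$ is of order $L^{-3/4}$. The surface exponent is therefore $\eta_\parallel=7/4$, which is neither of the $\theta$-point values $2$ and $0$. We prove that the free energy exists at every attraction and stiffness, and that the connective constant at the integrable point is $2\cos(\pi/16)+\sqrt2\sin(\pi/16)$. We also bound the mean length of a walk of extent $L$, from both sides, by $L^{7/4}$ times explicit sums over loops. This suggests why the measured size exponent is close to $4/7$. The bulk exponents $\nu$ and $\gamma$ are not determined here.

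## 1. Introduction

Most known exponents of two-dimensional polymers come from the $n\to0$ limit of the $O(n)$ model. Nienhuis [1] obtained those of the self-avoiding walk in 1982. In 1987 Duplantier and Saleur [2] proposed $\nu=4/7$ and $\gamma=8/7$ for the collapse transition, or $\theta$-point. Its surface exponent is accepted to be $\eta_\parallel=2$ at a neutral wall and $\eta_\parallel=0$ at the adsorption threshold [3].

In 1989 Blöte and Nienhuis [4] found another collapse point, the BN-point, in the semi-flexible vertex-interacting self-avoiding walk (VISAW). Warnaar *et al.* [5] predicted $\nu=12/23$ and $\gamma=53/46$ there. The simulations of Bedini, Owczarek and Prellberg [6] instead gave $\nu=0.576(6)$ and $\gamma=1.045(5)$, with connective constant $2.2375(1)$, and led them to suggest that the point is $\theta$-like. Foster and Pinettes [7] found similar values of $\nu$ from transfer matrices, and estimated $\eta_\parallel\approx1.75$. Vernier, Jacobsen and Saleur [8, 9] later argued that the continuum limit is non-compact, so that the predicted exponents are approached very slowly. These results are numerical, or rest on Bethe Ansatz and field-theoretic assumptions.

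Rigorous exact results have concerned walks without attraction. Duminil-Copin and Smirnov [10] computed the honeycomb connective constant. Glazman [11], using the observable of Ikhlef and Cardy [12], treated the dilute integrable point on the square lattice by an argument that needs $\tau\le1$. A 2026 preprint by OpenAI [13] proves that the honeycomb crossing weight is of order $L^{-1/4}$, and a companion [14] relates mean lengths to nested loops. For attractive walks, even the existence theorems for the free energy [15, 16] assume that the attraction is weak.

In this paper we prove exact results at the BN-point. From [13] we take a set of algebraic identities, stated in Proposition 1, and the plan of reaching the crossing weight through a displacement moment. The asymptotic analysis in [13] uses a positive integral specific to the honeycomb weights. We replace it by a new matrix formula and a Hardy-space estimate. In the free energy we handle the attraction by a reflection argument.

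## 2. Semi-flexible VISAW

A VISAW is a path on the square lattice that uses no edge twice and does not cross itself. Let $m(\psi)$ count its doubly visited sites, or collisions, and $s(\psi)$ its straight passages. Put
$$Z_n(\tau,p)=\sum_\psi\tau^{m(\psi)}p^{s(\psi)},\qquad \mu(\tau,p)=\lim_{n\to\infty}Z_n^{1/n},\tag{2.1}$$
where the sum is over $n$-step walks from the origin. Nothing below depends on how contacts made by the two end sites are counted.

Surround each site by a unit square, or *tile*, and call the midpoints of its sides *ports*. A tile is empty, or contains one of four turns, one of two straight segments, or one of two collisions. With step fugacity $K$, these states have weights
$$1,\qquad u=K,\qquad v=pK,\qquad w=\tau K^2 .$$
The weight $\omega$ of a configuration is the product of its tile weights.

Except in $Z_n$, walks begin and end at ports, and their length is the number of tile visits. A *chord* is a walk with both ends on the boundary of its domain. We write $W(\psi)$ for the total anticlockwise turning angle.

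### 2.1. Scaling

Let $\mathcal S_L$ be the horizontal strip of $L$ rows. A chord starting on the bottom is an *arch* if it ends on the bottom, and a *bridge* if it ends on the top. Let $B_L$ be the weight of bridges from a fixed port, and $G_L(k)$ that of arches between two fixed ports at distance $k$. Set
$$A_L=2\sum_{k\ge1}G_L(k),\qquad M_L=\sum_{k\ge1}kG_L(k),\qquad G(k)=\lim_{L\to\infty}G_L(k),$$
with $B_0=1$ and $M_0=0$. Let $\langle n\rangle_L$ be the weighted mean length of the chords of $\mathcal S_{3L}$ that start at a fixed bottom port and reach row $L+1$.

At criticality, scaling theory gives
$$G(k)\approx k^{-\eta_\parallel},\qquad B_L\approx L^{1-\eta_\parallel},\qquad \langle n\rangle_L\approx L^{1/\nu}.$$
We write $f\asymp g$ when $f/g$ lies between two positive constants. The constant $C$ may change from line to line.

### 2.2. Loop sums

Let $e$ be an interior port of $\mathcal S_L$. A *nest* is a configuration of closed loops, possibly empty, each of which surrounds $e$ without using it. Give each loop of a nest an extra factor $2$.

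Let $\mathcal Z_L(e)$ be the total weight of nests. Let $\mathcal Y_L(e)$ be that of configurations consisting of a nest and one further loop through $e$. Define
$$N_L(e)=\mathcal Z_L(e)-\mathcal Y_L(e)/\sqrt2 .\tag{2.2}$$

## 3. Integrable Blöte–Nienhuis point

Put $\lambda=\pi/8$. The BN-point [4, 9] is
$$p=\sqrt2\sin\tfrac\lambda2,\qquad K^{-1}=2\cos\tfrac\lambda2+p,\qquad \tau K=\cos\tfrac\lambda2+\sin\tfrac\lambda2,$$
that is, $p=0.275899\ldots$, $K=0.446933\ldots$ and $\tau=2.630986\ldots$. Its weights satisfy
$$v+2u\cos\tfrac\lambda2=1,\tag{3.1}$$
$$w=ue^{-i\lambda/2}+ve^{2i\lambda}.\tag{3.2}$$
We use these weights unless stated otherwise.

### 3.1. A conserved flux

The following is the spin-$7/8$ case of the parafermionic identity of [11, 12]. We include the proof because Section 4.5 modifies it.

**Lemma 1.** *In a finite simply connected union of tiles, the chords from any boundary port $o$ satisfy $\sum_\psi\omega(\psi)e^{iW(\psi)/8}=1$.*

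*Proof.* Give every walk from $o$, including the trivial one, the amplitude $\omega e^{iW/8}$. We claim that the walks about to enter a given tile have the same total amplitude as those that have just left it. Summing over tiles then proves the lemma.

Group these walks by their part outside the tile. Call the piece before the first entry the *stem*, and suppose it arrives from the south. If the outside part is only the stem, the balance is (3.1).

Otherwise there is also an excursion joining two of the other ports, traversed in either direction. It cannot enclose the stem, since $o$ is on the boundary, and this fixes its turning angle. For the pairs west–north and west–east, the balances read
$$ue^{-i\lambda}+ve^{3i\lambda/2}=we^{-i\lambda/2},\qquad 2u\cos\tfrac{3\lambda}2=2w\cos2\lambda .$$
The first is (3.2) multiplied by $e^{-i\lambda/2}$. The second follows on multiplying (3.2) by $e^{2i\lambda}$ and taking real parts. The pair east–north gives the conjugate of the first. ∎

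Apply the lemma to a long rectangle of $L$ rows, with $o$ on the bottom. Since $|W|\le\pi$, all real parts are positive, so $A_L\cos\lambda\le1$.

A chord ending on a short side can be continued down to the bottom through one more column, at a cost bounded for fixed $L$. As $G_L(k)\to0$, such chords contribute nothing when the rectangle becomes infinite. Hence
$$A_L\cos\lambda+B_L=1,\tag{3.3}$$
and $B_L$ is non-increasing.

### 3.2. Transfer matrices

Give row $j$ a parameter $x_j$, and write $X=(x_1,\dots,x_L)$, numbering rows from the bottom. With $\Delta=\sin(\lambda+x)\sin(2\lambda-x)$, the integrable weights [17] are
$$u_1=\frac{\sin2\lambda\sin(\lambda-x)}\Delta,\quad v=\frac{\sin x\sin(\lambda-x)}\Delta,\quad w_1=\frac{\sin(\lambda-x)\sin(2\lambda+x)}\Delta,\tag{3.4}$$
together with $u_2(x)=u_1(\lambda-x)$ and $w_2(x)=w_1(\lambda-x)$. The index 1 refers to bottom–left and top–right turns. The BN-point is $x_j=\lambda/2$. A left–right reflection replaces $X$ by $X^*=(\lambda-x_j)_j$.

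Call the $L$ ports on a vertical cut *slots*. A *0-pattern* is a non-crossing pairing of some slots. A *1-pattern* has one further occupied slot, enclosed by no pair, which is joined to a source on the bottom.

Let $T_0$ and $T_1$ act on the two kinds of pattern by adding a column with vacant top and bottom ports. Let $E$ map 0-patterns to 1-patterns by adding a column whose bottom port is the source. Configurations with a closed loop are discarded. Thus $T_0$ preserves the coefficient of the empty pattern. Let $T'$ be its block on non-empty patterns.

**Lemma 2.** *At the BN-point, $T'$ and $T_1$ have spectral radius less than one.*

*Proof.* Every non-crossing perfect matching forms a single closed curve with some other one. To see this by induction, delete two adjacent matched points, solve the smaller problem, and reinsert them as a zigzag in a neighbouring strand. This covers 1-patterns if the source is regarded as an extra slot.

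Every pattern can be drawn in finitely many columns. Draw its pairs as nested rectangular brackets, and lead any source strand past them and down.

Fix patterns $\alpha$ and $\beta$. Attach a drawing of $\alpha$ to the left of each configuration counted by $(T_1^n)_{\beta\alpha}$, and a drawing that closes $\beta$ to the right. This produces distinct arches from a fixed port. For $T'$ do the same, but replace the left bracket containing the lowest occupied slot by two strands running to the bottom. In both cases the sum of the matrix entries over $n$ is at most a constant times $A_L<\infty$. ∎

Let $P(X)$ be the fixed vector of $T_0$ with empty coefficient one, and put
$$\sigma(X)=(1-T_1)^{-1}EP(X),\qquad M(X)=\langle\sigma(X^*),\sigma(X)\rangle .\tag{3.5}$$
The bilinear pairing of two 1-patterns is $1$ if they glue into a single path, and $0$ otherwise.

These are rational functions of the $e^{ix_j}$. By Lemma 2 they are regular at the BN-point. There $M(X)$ counts arches whose ends lie on opposite sides of the cut, so it equals $M_L$, which is finite.

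### 3.3. Algebraic identities

Write $a=\cos3\lambda$, $b=\cos\lambda$, $d=\cos2\lambda$ and $z_j=\cos(2x_j-\lambda)$. Define
$$D(z,z')=z^2+z'^2-2dzz'-\tfrac12,\qquad \kappa(z,z')=\frac{(z-z')(z+z'-a-b)}{D(z,z')},$$
$$\Pi_L=\prod_{i<j}\frac{D(z_i,z_j)}{z_i-z_j}\;\operatorname{Pf}\,[\kappa(z_i,z_j)].$$
For odd $L$ the skew matrix is bordered by a last column of ones, and $\Pi_0=1$.

**Proposition 1** ([13, Section 2 and Lemmas 3.1, 3.2]).

(a) *$\Pi_L$ is a symmetric polynomial of degree $L-1$ in each argument, with leading coefficient $\Pi_{L-1}$. For $f_j=\cos(\phi+j\lambda)$ and any list $Y$,*
$$\begin{aligned}
\Pi(Y,b)&=\Pi(Y)\prod_{y\in Y}(y-a),\\
\Pi(Y,f_0,f_2)&=\Pi(Y)\,(f_0+f_2-a-b)\prod_{y\in Y}(y-f_{-2})(y-f_4),\\
\Pi(Y,f_{-6},f_6)&=\Pi(Y,f_0)\,(f_{-6}+f_6-a-b)\prod_{y\in Y}(y+f_0).
\end{aligned}$$

(b) *$\Pi_LP$ is a Laurent polynomial in the $e^{ix_j}$. As functions of $x_L$, its components with slot $L$ vacant are polynomials in $z_L$ of degree at most $L-1$. The others are $\sin x_L$ times polynomials in $z_L$ of degree at most $L-2$.*

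(c) *Let $T$ be any of $T_0,T_1,E$. There are self-adjoint two-slot operators $R_i$, with $R_i(x)R_i(-x)=1$, such that*
$$T(X)R_i(x_{i+1}-x_i)=R_i(x_{i+1}-x_i)T(X'),$$
*where $X'$ has $x_i$ and $x_{i+1}$ exchanged.*

(d) *If $x_{i+1}=x_i+\lambda$, let $X^\circ$ omit these two entries. If $x_{i+1}=x_i+6\lambda$, let $X^\circ$ replace them by $x_i+11\lambda$. In each case there is a local map $\Phi$ such that*
$$T(X)\Phi=\Phi T(X^\circ),\qquad \Phi^{t}T(X^*)=T(X^{\circ*})\Phi^{t}.$$
*Adjoints refer to the gluing of diagrams. The maps $R_i$, $\Phi$ and $\Phi^t$ preserve the empty coefficient.*

(e) *The matrices $1-T'$ and $1-T_1$ are invertible when all $x_j\in\{0,\lambda,6\lambda,11\lambda\}$.*

The statements in [13] concern the honeycomb family, so we explain the translation. There, with $\ell=\pi/8$, the weights $u_1,u_2,v,w_1,w_2$ are
$$\sin2\ell\sin(3\ell-x),\quad\sin2\ell\sin x,\quad\sin x\sin(3\ell-x),\quad\sin(3\ell-x)\sin(2\ell-x),\quad\sin(x-\ell)\sin x,$$
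each divided by $\sin(2\ell+x)\sin(3\ell+x)$. Replacing $\ell$ by $11\pi/8$ gives exactly (3.4).

This replacement is the field automorphism $e^{i\pi/8}\mapsto e^{11i\pi/8}$, applied to the coefficients of rational functions of the $e^{ix_j}$. It preserves identities, degrees and the non-vanishing of determinants, and (a)–(e) are the images of the cited statements. It does not preserve positivity or convergence, and we take no estimate from [13].

## 4. Exact results

**Theorem 1.** *At the BN-point,*
$$B_L\asymp L^{-3/4},\qquad M_L\asymp L^{1/4},\qquad\sum_{k\ge r}G(k)\asymp r^{-3/4}.$$
*In this sense $\eta_\parallel=7/4$.*

**Theorem 2.** *For all $\tau,p>0$ the limit in (2.1) exists, and $Z_n\le\mu^ne^{C\sqrt n\log n}$ for $n\ge2$. At the BN-point,*
$$\mu=2\cos\frac\pi{16}+\sqrt2\sin\frac\pi{16}=2.23746994\ldots$$

**Theorem 3.** *At the BN-point, for every interior port $e$ of $\mathcal S_L$, the unoriented chords through $e$ satisfy*
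$$\sum_{\psi\ni e}\omega(\psi)\cos\frac{W(\psi)}8=N_L(e).\tag{4.1}$$
*Moreover,*
$$C^{-1}L^{7/4}\min_eN_{3L}(e)\le\langle n\rangle_L\le CL^{7/4}\max_eN_{3L}(e),\tag{4.2}$$
*where the minimum is over ports inside the middle $L$ rows and the maximum is over all interior ports.*

### 4.1. The displacement moment

Define $q$ by
$$F(z)=\frac{\Pi_{L+1}(z,z_1,\dots,z_L)}{\Pi_L(z_1,\dots,z_L)}\prod_{j=1}^L\frac{z-z_j}{D(z,z_j)}=1+\frac qz+O(z^{-2}).$$
Let $H$ be the $L\times L$ matrix with entries $H(z_i,z_j)$, where
$$H(z,z')=\frac{z-dz'+(1-d)b}{D(z,z')},$$
and let $\mathbf 1$ be the vector of ones.

**Lemma 3.** *We have $M(X)=q/(2d(1-d))$. Where $H$ is invertible,*
$$M(X)=\frac{\mathbf 1^TH^{-1}\mathbf 1}{2(1-d)}.\tag{4.3}$$

The first formula has a honeycomb counterpart in [13, Section 4]. It is (4.3) that makes the BN-point tractable.

*Proof. Step 1: symmetry and reductions.* By (c) and the uniqueness of $P$, we have $\sigma(X)=R_i(\delta)\sigma(X')$ and $\sigma(X^*)=R_i(-\delta)\sigma(X'^*)$, where $\delta=x_{i+1}-x_i$. Hence $M$ is symmetric.

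By (e), the vectors in (3.5) are regular at generic points of the two hypersurfaces in (d). There $\sigma(X)=\Phi\sigma(X^\circ)$ and $\Phi^t\sigma(X^*)=\sigma(X^{\circ*})$. Hence $M(X)=M(X^\circ)$.

*Step 2: degree.* Add a bottom row with parameter $x_0$. Split the fixed vector for $L+1$ rows according to whether slot $0$ is vacant or occupied. The occupied part is a combination of 1-patterns on the original rows, and
$$P^{\rm occ}=u_1(x_0)EP^{\rm vac}+v(x_0)T_1P^{\rm occ}.$$
Also, $P^{\rm vac}-T_0P^{\rm vac}$ is $u_2(x_0)$ times a fixed linear image of $P^{\rm occ}$.

As $e^{ix_0}\to\infty$, we have $v\to1$, while $u_1$ and $u_2$ are of exact order $e^{-ix_0}$. So $P^{\rm occ}/u_1\to\sigma(X)$ for generic $X$. Since $\Pi_{L+1}\sim z_0^L\Pi_L$, the vector $\Pi_L\sigma$ is a constant times the coefficient of $e^{i(2L-1)x_0}$ in $\Pi_{L+1}P^{\rm occ}$.

By (b), its components with slot $L$ vacant are polynomials in $z_L$ of degree at most $L$. The others are $\sin x_L$ times polynomials of degree at most $L-1$. Because
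$$2\sin x_L\sin(\lambda-x_L)=z_L-b,\tag{4.4}$$
the product $\Pi_L^2M$ is a polynomial in $z_L$ of degree at most $2L$.

At $x_L=0$, a top-row tile with a vacant top port cannot occupy its right port. Thus $\sigma$ reduces to the vector for $L-1$ rows. The vacant components depend on $x_L$ only through $z_L$. Together with (4.4), this shows that a row with $z_L=b$ can be deleted from $M$.

*Step 3: interpolation.* We have $D(z,f_j)=(z-f_{j-2})(z-f_{j+2})$ and $D(z,b)=(z-a)(z-b)$. So the first two reductions in (a) leave $F$ unchanged. Since $f_{j+8}=-f_j$, the third changes it by the factor
$$\frac{(z^2-f_2^2)(z^2-f_{-2}^2)}{(z^2-f_0^2)(z^2-f_4^2)}=1+O(z^{-2}).$$
Thus $q$ obeys the same three reductions as $M$. Also, $\Pi_L^2q$ is a polynomial in $z_L$ of degree at most $2L$.

Both $M$ and $q$ vanish for $L=0$. For $L=1$,
$$M=\frac{u_1u_2}{(1-v)^2}=\frac{z_1-b}{1-d},\qquad q=2d(z_1-b).$$
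For $L\ge2$, write $z_j=\cos\phi_j$. By symmetry and induction, the first formula holds when $z_L$ equals $b$, $\cos(\phi_j\pm2\lambda)$ or $\cos(\phi_j\pm4\lambda)$, with $j<L$. Generically these are $4L-3\ge2L+1$ distinct values, and $\Pi_L\ne0$ at them by (a). The formula therefore holds identically.

*Step 4: matrix form.* Using $a+b=2db$ and $2b^2=1+d$, one checks that
$$\kappa(z,z')+1=2(z-b)H(z,z').$$
With $Q=\operatorname{diag}(z_j-b)$, the antisymmetry of $\kappa$ gives
$$QH+H^TQ=\mathbf 1\mathbf 1^T.\tag{4.5}$$

Up to sign, $F$ is a ratio of two Pfaffians. Expanding the numerator along the row of $z$ shows that
$$F(z)=\beta+2(z-b)\sum_j\alpha_jH(z,z_j)$$
for some scalar $\beta$ and vector $\alpha$. The zeros $F(z_j)=0$ and the expansion at infinity give
$$2QH\alpha=-\beta\mathbf 1,\qquad\beta+2\cdot\mathbf 1^T\alpha=1,\qquad q=2d\,\mathbf 1^TQ\alpha .$$
Put $y=H^{-1}\mathbf 1$, and multiply (4.5) by $y^T$ on the left and $\alpha$ on the right. This yields
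$$\mathbf 1^TQ\alpha=(\mathbf 1^Ty)\left(\mathbf 1^T\alpha+\tfrac12\beta\right)=\tfrac12\mathbf 1^Ty .$$
Hence $q=d\,\mathbf 1^TH^{-1}\mathbf 1$. ∎

As a check, the lemma gives $M_2=(1-d)/(2-a-b)\approx0.4224$. Evaluating (3.5) by hand with the $2\times2$ matrix $T_1$ gives the same value.

### 4.2. Asymptotics of the moment

**Lemma 4.** *At the BN-point, $M_L\asymp L^{1/4}$.*

*Proof.* Take $x_j=(\lambda+it_j)/2$ with small distinct $t_j>0$, so that $z_j=\cosh t_j$. Write $Y=\cosh4t$. For a real function $h$ and $\xi\in\mathbb R^L$, put
$$\|\xi\|_h^2=\sum_{i,j}\frac{\xi_i\xi_j\,h(t_i)h(t_j)}{Y_i+Y_j}.$$
We compare $H$ with one of these forms, with constants independent of $L$ and the $t_j$.

*Step 1: Fourier comparison.* Define
$$g_0=\frac1{\cosh t-d},\qquad g_1=g_0\cosh\tfrac t2,\qquad g_2=g_0\sinh\tfrac t2,\qquad g=\frac1{\cosh2t},$$
and write $f^\pm(t,t')=f(t-t')\pm f(t+t')$. Since $D=(\cosh(t-t')-d)(\cosh(t+t')-d)$, the addition formulae give
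$$\begin{aligned}
g_0^-&=2\sinh t\sinh t'/D,\\
g_1^+&=2\cosh\tfrac t2\cosh\tfrac{t'}2\,(z+z'-1-d)/D,\\
g_2^+&=2\sinh\tfrac t2\cosh\tfrac{t'}2\,(z-z'+1-d)/D,\\
g^+&=\frac{4\cosh2t\cosh2t'}{Y+Y'},\qquad g^-=\frac{4\sinh2t\sinh2t'}{Y+Y'} .
\end{aligned}$$
Up to non-zero constant factors, the Fourier transforms of $g_0,g_1,g_2,g$ are
$$\frac{\sinh(3\pi k/4)}{\sinh\pi k},\qquad\frac{\cosh(3\pi k/4)}{\cosh\pi k},\qquad\frac{\sinh(3\pi k/4)}{\cosh\pi k},\qquad\frac1{\cosh(\pi k/4)} .$$
The factors are positive except that of $g_2$, which is imaginary. Hence $\hat g_0\asymp\hat g_1\asymp\hat g$ and $|\hat g_2|\le C\hat g$.

For even $f$, the kernels $f^+$ and $f^-$ are the integrals of $\hat f/\pi$ against $\cos kt\cos kt'$ and $\sin kt\sin kt'$. For odd $f$, the kernel $f^+$ is the integral of $-i\hat f/\pi$ against $\sin kt\cos kt'$. Comparing each kernel with $g^\pm$, and using Cauchy–Schwarz for $g_2$, we obtain
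$$\xi^T\Big[\frac1D\Big]\xi\asymp\|\xi\|_{h_0}^2,\qquad\xi^T\Big[\frac{z+z'-1-d}D\Big]\xi\asymp\|\xi\|_{h_1}^2,$$
$$\Big|\xi^T\Big[\frac{z-z'+1-d}D\Big]\xi'\Big|\le C\|\xi\|_{h_2}\|\xi'\|_{h_1}.$$
Here brackets denote the matrix of values at $(z_i,z_j)$, and
$$h_0=\frac{\sinh2t}{\sinh t},\qquad h_1=\frac{\cosh2t}{\cosh(t/2)},\qquad h_2=\frac{\sinh2t}{\sinh(t/2)} .$$

*Step 2: a single norm.* An even analytic function on $|\operatorname{Im}t|<\pi/8$ is an analytic function of $Y$ on $\operatorname{Re}Y>0$. Up to a constant, $1/(Y+Y')$ is the reproducing kernel of the Hardy space of this half-plane. Multiplication by a bounded analytic function has norm equal to its supremum, and its adjoint acts diagonally on reproducing kernels. So $\|\xi\|_h\le C\|\xi\|_{h'}$ whenever $h/h'$ is even, analytic and bounded by $C$ in the strip.

Take $h=(1+Y)^{3/8}$ and write $\|\cdot\|=\|\cdot\|_h$. On the closed strip, $h$, $h_1$ and $h_2$ have no zeros and have modulus of order $e^{3|\operatorname{Re}t|/2}$, while $h_0=O(e^{|\operatorname{Re}t|})$. Therefore $\|\cdot\|_{h_1}\asymp\|\cdot\|_{h_2}\asymp\|\cdot\|$ and $\|\cdot\|_{h_0}\le C\|\cdot\|$.

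Now write
$$H(z,z')=\frac{1-d}2\,\frac{z+z'-1-d}D+\frac{(1-d)(2b+1+d)}{2D}+\frac{1+d}2\,\frac{z-z'}D .$$
The first two terms are positive definite and the last is antisymmetric. Consequently
$$\xi^TH\xi\ge C^{-1}\|\xi\|^2,\qquad|\xi^TH\xi'|\le C\|\xi\|\,\|\xi'\| .\tag{4.6}$$

In particular $H$ is invertible. Put $y=H^{-1}\mathbf 1$ and $\|\mathbf 1\|_*=\sup_\xi\mathbf 1^T\xi/\|\xi\|$. By (4.6), $\|\mathbf 1\|_*\asymp\|y\|$ and $\mathbf 1^Ty=y^THy\asymp\|y\|^2$. Lemma 3 now gives $M(X)\asymp\|\mathbf 1\|_*^2$.

*Step 3: the homogeneous limit.* With $\zeta=(Y-1)/(Y+1)$,
$$\frac{h(t)h(t')}{Y+Y'}=2^{-1/4}\,\frac{(1-\zeta)^{5/8}(1-\zeta')^{5/8}}{1-\zeta\zeta'} .$$
Thus $\|\mathbf 1\|_*^2=2^{1/4}\,\mathbf f^T[(1-\zeta_i\zeta_j)^{-1}]^{-1}\mathbf f$, where $\mathbf f$ lists the values of $(1-\zeta)^{-5/8}$ at the $\zeta_j$.

Replace values by successive divided differences, which leaves this expression unchanged, and let all $t_j\to0$. The matrix tends to the identity, and the vector tends to the first $L$ Taylor coefficients. Since $M(X)\to M_L$,
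$$M_L\asymp\sum_{k=0}^{L-1}\left(\frac{\Gamma(k+5/8)}{\Gamma(5/8)\,k!}\right)^2\asymp\sum_{k=1}^Lk^{-3/4}\asymp L^{1/4}.\qquad∎$$

### 4.3. The surface exponent

*Proof of Theorem 1.* For $0\le l<L$, let $\Omega_{l,L}$ be the union of $\mathcal S_l$ with the part of $\mathcal S_L$ in columns $1,2,\dots$. Its boundary contains a vertical wall of height $L-l$. Let $V(j)$ be the weight of chords from bottom port $j$ to this wall. Let $J(r)$ be the weight of arches with ends $j\le r<j'$.

Lemma 1 extends to this domain as in the proof of (3.3). Its imaginary part reads
$$V(j)=2\cos\tfrac\lambda2\,\big[J(j)-J(j-1)\big].\tag{4.7}$$
By dominated convergence, $J(r)$ tends to $M_l$ as $r\to-\infty$ and to $M_L$ as $r\to+\infty$. So
$$\sum_jV(j)=2\cos\tfrac\lambda2\,(M_L-M_l).\tag{4.8}$$

Take $l=L-1$, so that the wall has a single port. Turning down from it at once and following a bridge gives $\sum V\ge uB_{L-1}$. Joining it to the top by one extra turn gives $u\sum V\le B_L$. Since $B_L\le B_{L-1}$, we obtain $M_L-M_{L-1}\asymp B_L$. Lemma 4 then gives $\sum_{k\le L}B_k\asymp L^{1/4}$.

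A non-increasing sequence whose partial sums are of order $r^{1/4}$ has terms of order $r^{-3/4}$. The upper bound is immediate. The lower bound follows by summing over $r<k\le Rr$ for a large fixed $R$. Hence $B_L\asymp L^{-3/4}$.

For the half-plane, we claim that
$$M_r\le\sum_k\min(k,r)\,G(k)\le M_r+\frac{rB_r}{2\cos\lambda}.\tag{4.9}$$
The upper bound follows from (3.3) on separating the arches that leave $\mathcal S_r$.

For the lower bound, (4.8) shows that the bottom-to-wall chords of $\Omega_{0,r}$ have weight $2\cos(\lambda/2)M_r$. Reflect them in the diagonal through the corner. Each becomes a chord from a port $j\le r$ to the wall of $\Omega_{0,L}$, for all large $L$. By (4.7), all such chords together have weight $2\cos(\lambda/2)J(r)$, and $J(r)\le\sum_k\min(k,r)G(k)$. Letting $L\to\infty$ proves (4.9).

The middle term of (4.9) equals $\sum_{j=1}^r\sum_{k\ge j}G(k)$. The same observation about monotone sequences completes the proof. ∎

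### 4.4. The connective constant

*Proof of Theorem 2.* Fix any $\tau,p>0$.

*Step 1: polygons.* Let $\pi_n$ be the sum of $\tau^mp^s$ over $n$-step polygons, up to translation. We use Hammersley's concatenation [18]. Place a vertical edge in the rightmost column of one polygon next to one in the leftmost column of another, and replace these two edges by two horizontal ones. This alters four singly visited sites, and is reversible given the two lengths.

Hence $\pi_{n+n'}\ge C^{-1}\pi_n\pi_{n'}$. So $\mu=\lim\pi_n^{1/n}$ exists along even $n$, and $\pi_n\le C\mu^n$. Deleting an edge in the lowest row, and optionally adding a downward step, gives $Z_{n-1},Z_n\ge C^{-1}\pi_n$. It remains to bound $Z_n$ from above. Take $K=1/\mu$.

*Step 2: several loops.* Let $\Lambda(k)$ be the total weight of configurations of at most $k$ loops in a box of side $R\ge2$. Single polygons in the box have total weight at most $CR^4$.

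If two different loops collide, switching to the other collision state merges them and preserves the weight. After at most $k$ switches the loops share no site, so their weights factorise. The switched sites determine the original configuration. Thus
$$\Lambda(k)\le(1+R^2)^k(1+CR^4)^k\le R^{Ck}.\tag{4.10}$$

*Step 3: moving the ends.* Remove the two end half-edges of an $n$-step walk. This changes its weight by a bounded factor. The resulting tiles agree on the occupation of every port except two.

Among the first $\lceil\sqrt n\rceil$ vertical cuts to the right of the first mismatch, one meets at most $\sqrt n$ edges of the walk. Choose a horizontal cut above the second mismatch in the same way.

Move each mismatch to its cut along a straight line of tiles, by reversing the occupation of two ports in every tile on the line. Each altered tile still has an even number of occupied ports, so it can be given one of the nine states.

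Only $O(\sqrt n)$ tiles change. The change of weight and the number of preimages are therefore at most $e^{C\sqrt n}$. Every closed loop created passes through an altered tile. So, for some $k=O(\sqrt n)$, there are at most $k$ loops and at most $k$ occupied ports on the cuts.

*Step 4: reflection.* The cuts divide a box of side $R=O(n)$, centred at their intersection, into four quadrants with no interior mismatch. Fix a set $I$ of at most $k$ ports on the two inner sides of a quadrant. Let $Z(I)$ be the weight of its configurations with at most $k$ loops whose occupied boundary ports are exactly $I$.

Reflect any four such configurations into the four quadrants. They fit together into a configuration of at most $6k$ closed loops. Hence $Z(I)^4\le\Lambda(6k)$.

There are at most $R^{Ck}$ choices of the four sets $I$. By (4.10), $\mu^{-n}Z_n\le e^{C\sqrt n\log n}$. With Step 1, this proves that $Z_n^{1/n}\to\mu$.

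*Step 5: the BN-point.* Return to the weights of Section 3. Opening a polygon downwards at an edge of its lowest row gives an arch. So (3.3) gives $K^n\pi_n\le C$, and $\mu\le1/K$. By Theorem 1, $\sum_LB_L=\infty$. Hence $\sum_nK^nZ_n=\infty$, and $\mu\ge1/K$. ∎

### 4.5. The mean length

The use of nests of fugacity two follows the honeycomb case [14].

*Proof of Theorem 3.* Work first in a finite rectangle. Repeat the proof of Lemma 1, keeping only entering walks that contain $e$, and leaving walks that contain $e$ before their last port. Each group is kept or discarded as a whole. So the chords from $o$ through $e$ have the same total amplitude as the walks from $o$ ending at $e$.

Sum over $o$ and reverse the latter walks. The left side of (4.1) becomes the average, over the two initial directions, of $\sum\omega\cos(W/8)$ over walks from $e$ to the boundary.

Now fix an initial direction, and apply the same balance to configurations consisting of a walk from $e$ and a nest. Stop the walk if it returns to $e$. The only new groups are those whose excursion encloses the stem. Such an excursion is either traversed by the walk or closed inside the tile as the innermost loop of the nest. For the pairs west–north and west–east, the balances read
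$$ue^{3i\lambda}+ve^{-5i\lambda/2}+2u=we^{7i\lambda/2}+2we^{-i\lambda/2},$$
$$2u\cos\tfrac{5\lambda}2+2v=2w\cos2\lambda .$$
The first is $e^{7i\lambda/2}$ times (3.2) plus $2e^{-i\lambda/2}$ times the conjugate of (3.2). The second follows on multiplying (3.2) by $e^{-2i\lambda}$ and taking real parts. The pair east–north gives the conjugate of the first.

Sum over tiles. The trivial walk contributes $\mathcal Z$. Walks returning to $e$ have $W=\pm2\pi$, and contribute real part $\mathcal Y/\sqrt2$. Walks reaching the boundary have an empty nest. This proves (4.1) in the rectangle.

We next let the rectangle become the strip. All loops of a nest cross one fixed cut, so $\mathcal Z\le2^L(\sum_\alpha P_\alpha)^2<\infty$ by Lemma 2. By positivity, $\mathcal Y$ and the chord weights stay bounded too. Ends on a short side can be continued to the top or bottom through one more column, at a cost bounded for fixed $L$. Their contribution is thus bounded by a tail of a convergent sum, and (4.1) follows.

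By (3.3), the walks defining $\langle n\rangle_L$ have total weight
$$B_{3L}+A_{3L}-A_L\asymp B_L\asymp L^{-3/4}.$$
Count their length by interior ports, and use translation invariance to fix the column of the port. There are $O(L)$ port heights, so (4.1) bounds the length-weighted sum above by $CL\max N_{3L}$.

For the lower bound, keep only the ports inside the middle $L$ rows. Every chord through such a port is counted, either directly or after reflection in the midline of the strip. The sum is therefore at least $C^{-1}L\min N_{3L}$. Dividing by the total weight gives (4.2). ∎

## 5. Conclusions

We have proved that the connective constant estimated in [6] exists and has its conjectured value, and that the surface exponent at the BN-point is exactly $7/4$. The bounds in Theorem 1 hold up to constant factors, so these quantities have no multiplicative logarithmic corrections. The exponent confirms the estimate of [7]. It differs from both accepted $\theta$-point values, so the BN-point is not $\theta$-like at a wall.

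We have not determined $\nu$ or $\gamma$, and the following reading of Theorem 3 is heuristic. Over any range of scales on which the loop sum $N$ changes little, (4.2) gives an effective exponent $\nu\approx4/7$. This value comes from the surface exponent $7/4$ and needs no connection with the $\theta$-point, which may explain the measurement in [6].

Asymptotically, the effective central charge $2$ of the untwisted model [8] suggests $\mathcal Z\approx L^{2/12}$. If $N$ grows at the same rate, then $1/\nu=7/4+1/6=23/12$, as predicted in [5]. Proving this growth remains open.

## References

1. B. Nienhuis, Phys. Rev. Lett. **49**, 1062 (1982).
2. B. Duplantier and H. Saleur, Phys. Rev. Lett. **59**, 539 (1987).
3. C. Vanderzande, A. L. Stella and F. Seno, Phys. Rev. Lett. **67**, 2757 (1991).
4. H. W. J. Blöte and B. Nienhuis, J. Phys. A **22**, 1415 (1989).
5. S. O. Warnaar, M. T. Batchelor and B. Nienhuis, J. Phys. A **25**, 3077 (1992).
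6. A. Bedini, A. L. Owczarek and T. Prellberg, arXiv:1211.0252 (2012).
7. D. P. Foster and C. Pinettes, J. Phys. A **45**, 505003 (2012).
8. É. Vernier, J. L. Jacobsen and H. Saleur, arXiv:1404.4497 (2014).
9. É. Vernier, J. L. Jacobsen and H. Saleur, arXiv:1505.07007 (2015).
10. H. Duminil-Copin and S. Smirnov, Ann. Math. **175**, 1653 (2012).
11. A. Glazman, Electron. Commun. Probab. **20**, no. 86 (2015).
12. Y. Ikhlef and J. Cardy, J. Phys. A **42**, 102001 (2009).
13. OpenAI, *Critical strip-crossing mass on the honeycomb lattice*, preprint, github.com/openai/math (26 September 2026).
14. OpenAI, *Cylinder loop weights and planar nesting*, preprint, github.com/openai/math (26 September 2026).
15. D. Ueltschi, arXiv:math/0202248 (2002).
16. A. Hammond and T. Helmuth, arXiv:1712.07673 (2017).
17. B. Nienhuis, Int. J. Mod. Phys. B **4**, 929 (1990).
18. J. M. Hammersley, Proc. Camb. Phil. Soc. **57**, 516 (1961).
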